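\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsthm,amssymb,amsmath}
\usepackage{enumerate}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}

\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{S}^1}
\newcommand{\Diff}{\mathsf{Diff}}
\newcommand{\Homeo}{\mathsf{Homeo}}
\newcommand{\PSL}{\mathsf{PSL}}
\newcommand{\SO}{\mathsf{SO}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\Int}{\mathsf{Int}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\newtheorem{step}{Step}
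\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title[Locally discrete or dense]{Locally discrete or dense: closures of groups of real-analytic circle diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the $C^\infty$ closure of every non-elementary group of real-analytic circle diffeomorphisms which is not locally discrete. Up to conjugacy and finite covers, it is either $\PSL(2,\R)$ or the whole group of orientation-preserving smooth diffeomorphisms. In particular, discreteness and local discreteness are equivalent for non-elementary groups. The same alternative holds for minimal expanding groups of smooth diffeomorphisms. As applications, we classify the closed transitive subgroups of $\Diff_+^\infty(\T)$, we show that a cocompact Fuchsian group and any one non-projective diffeomorphism generate a dense subgroup, and we prove that the pairs generating a dense subgroup form a non-empty open set.

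\smallskip
{\noindent\footnotesize\textbf{MSC\textup{2020}:} Primary 37C85, 57S05. Secondary 22E65, 37E10.}
\end{abstract}

\maketitle

\section{Introduction and results}

\subsection{On discrete and locally discrete groups}
A non-elementary subgroup of $\PSL(2,\R)$ is either discrete or dense. Since the work of Ghys \cite{Ghys93} on groups generated by elements close to the identity, a guiding problem has been to understand what remains of this alternative in the group $\Diff_+^\omega(\T)$ of real-analytic circle diffeomorphisms. Without local compactness, a sequence tending to the identity has no evident reason to produce a one-parameter subgroup. The theory has therefore been built on a local substitute for discreteness.

We call a subgroup of $\Homeo_+(\T)$ \emph{non-elementary} if it preserves no probability measure. Such a group has a unique minimal set, which is the circle or a Cantor set.

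\begin{dfn}\label{d:locdisc}
A non-elementary subgroup $G\subset\Diff_+^\infty(\T)$ is \emph{locally discrete} if no sequence of non-trivial elements of $G$ converges to the identity, in the $C^1$ topology, on an open interval meeting the minimal set.
\end{dfn}

For real-analytic groups this is the definition of \cite{ends}. If the group is also finitely generated, it agrees with the definition of \cite{pingpong}, where all intervals are allowed, because stabilizers of gaps are cyclic by Hector's lemma.

Locally discrete groups have been described in great detail by Deroin, Kleptsyn and Navas \cite{DKN18}, Filimonov and Kleptsyn \cite{FK}, Deroin \cite{Deroin}, and Alvarez \textit{et al.}\ \cite{ends,pingpong}. For the other groups, the basic fact is that they approximate flows on small intervals (Shcherbakov, Nakai \cite{Nakai}, Rebelo \cite{Rebelo}, Loray and Rebelo \cite{LR}). This gives no control on the approximating elements outside these intervals, and it leaves open the following question, recorded in \cite[\S 2.2]{ends} and \cite[Remark 1.9]{pingpong}.

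\begin{ques}\label{q:main}
Is every discrete subgroup of $\Diff_+^\omega(\T)$ locally discrete?
\end{ques}

Here discreteness refers to the $C^1$ topology. According to \cite{pingpong}, Deroin has found counterexamples to the analogous statement for groups of $C^2$ diffeomorphisms. Our main result answers the question for non-elementary groups, by computing their closures. For $k\ge1$, let $\PSL^{(k)}(2,\R)$ be the group of lifts of elements of $\PSL(2,\R)$ to the $k$-fold cover of the circle. Let $\Diff^{(k)}(\T)$ be the centralizer in $\Diff_+^\infty(\T)$ of the rotation of order $k$, so that $\Diff^{(1)}(\T)=\Diff_+^\infty(\T)$. Unless stated otherwise, closures and density refer to the $C^\infty$ topology.

\begin{thmA}\label{t:analytic}
Let $G\subset\Diff_+^\omega(\T)$ be a non-elementary subgroup. Exactly one of the following holds:
\begin{enumerate}[\rm (1)]
\item $G$ is locally discrete;
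\item $G$ is $C^\omega$ conjugate to a dense subgroup of $\PSL^{(k)}(2,\R)$, for some $k\ge1$;
\item $G$ is $C^\omega$ conjugate to a dense subgroup of $\Diff^{(k)}(\T)$, for some $k\ge1$.
\end{enumerate}
\end{thmA}

The group need not be finitely generated. The proof does not use the structure theory of locally discrete groups, and it turns that theory into one of discrete groups.

\begin{corA}\label{c:discrete}
Let $G\subset\Diff_+^\omega(\T)$ be non-elementary and let $1\le r\le\infty$. Then $G$ is discrete in the $C^r$ topology if and only if it is locally discrete. If $G$ is discrete, finitely presented and has bounded torsion, then it is virtually free or $C^\omega$ conjugate to a finite central extension of a cocompact Fuchsian group.
\end{corA}

\begin{proof}
A locally discrete group is $C^1$ discrete, hence $C^r$ discrete. The groups in cases (2) and (3) of Theorem \ref{t:analytic} are not $C^\infty$ discrete, hence not $C^r$ discrete. The last assertion is known for locally discrete groups \cite[Theorem 1.10]{pingpong}.
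\end{proof}

\begin{rem}
Ghys \cite{Ghys93} showed that a non-solvable group generated by finitely many real-analytic diffeomorphisms sufficiently close to the identity is not discrete. When such a group is non-elementary, it thus falls in case (2) or (3). We do not treat Question \ref{q:main} for elementary groups, and we make no claim about closures in the real-analytic topology.
\end{rem}

\subsection{Closed subgroups of the group of smooth diffeomorphisms}
A group $G$ of circle diffeomorphisms is \emph{expanding} if for every $x\in\T$ there exists $g\in G$ with $g'(x)>1$. In Theorem \ref{t:analytic}, the main role of analyticity is to ensure that a group which is not locally discrete is minimal and expanding. The underlying result is the following.

\begin{thmA}\label{t:smooth}
Let $G\subset\Diff_+^\infty(\T)$ be a minimal, expanding subgroup which is not locally discrete. Then the closure of $G$ is $C^\infty$ conjugate to $\PSL^{(k)}(2,\R)$ or to $\Diff^{(k)}(\T)$, for some $k\ge1$.
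\end{thmA}

A minimal group preserving a probability measure is topologically conjugate to a group of rotations, and so cannot be expanding. Hence $G$ is automatically non-elementary. Note also that the three assumptions are necessary for the conclusion.

Ghys \cite[\S 4]{Ghys01} proposed a list of the closed transitive subgroups of $\Homeo_+(\T)$, and Giblin and Markovic \cite{GM} confirmed it for subgroups containing a non-constant path. In the smooth category we obtain the corresponding list with no connectedness assumption.

\begin{corA}\label{c:transitive}
Every closed subgroup of $\Diff_+^\infty(\T)$ acting transitively on $\T$ is $C^\infty$ conjugate to $\SO(2)$, to $\PSL^{(k)}(2,\R)$ or to $\Diff^{(k)}(\T)$, for some $k\ge 1$.
\end{corA}

The next two statements have classical counterparts for simple Lie groups. For the second one, compare Kuranishi \cite{Kuranishi}, and also Akhmedov and Cohen \cite{AC}, who constructed finitely generated dense subgroups of $\Diff^1_+(\T)$.

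\begin{corA}\label{c:lattice}
Let $\Gamma\subset\PSL(2,\R)$ be a cocompact lattice and let $f\in\Diff_+^\infty(\T)\setminus\PSL(2,\R)$. Then $\langle\Gamma,f\rangle$ is dense in $\Diff_+^\infty(\T)$.
\end{corA}

\begin{corA}\label{c:open}
For every $n\ge2$, the $n$-tuples which generate a dense subgroup of $\Diff_+^\infty(\T)$ form a non-empty open subset of $\Diff_+^\infty(\T)^n$.
\end{corA}

\subsection{From arcs to the whole circle}
By an \emph{arc} we always mean a compact interval of $\T$, with non-empty interior and different from $\T$.

\begin{dfn}
A subgroup $G\subset\Diff_+^\infty(\T)$ is \emph{dense on arcs} if for every $\phi\in\Diff_+^\infty(\T)$ and every arc $A$, some sequence of elements of $G$ converges to $\phi$ in the $C^\infty$ topology on $A$.
\end{dfn}

The passage from local flows to density on arcs follows known lines. It is a version for pseudogroups of Lie's classification of algebras of vector fields on the line; see Belliart \cite{Belliart} and Rebelo and Silva \cite{RS} for results of this kind in the analytic setting. The new ingredient of this paper is the following principle.

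\begin{thmA}\label{t:global}
A subgroup of $\Diff_+^\infty(\T)$ which is dense on arcs is dense.
\end{thmA}

An element approximating $\phi$ outside a small interval may have enormous derivatives inside it, and the hypothesis gives no bound on them. We use two ways of composing such elements so that each trajectory meets an uncontrolled interval at most once. The first is a recursion of Thue--Morse type. It makes an element approach the identity on an arc at an arbitrarily fast exponential rate, while its derivatives on the circle grow at most at a fixed exponential rate. Commutators of such elements tend to the identity everywhere. The second produces elements which contract much more than they expand. Conjugating by them turns a sequence tending to the identity into a flow supported in an arc. The simplicity of diffeomorphism groups then gives the conclusion.

\subsection{Organization of the paper}
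Section \ref{s:prelim} collects estimates and classical results. In Section \ref{s:local} we study limits of elements of the group on intervals. Section \ref{s:global}, which is independent of Section \ref{s:local}, contains the proof of Theorem \ref{t:global}. The remaining results are deduced in Section \ref{s:proofs}.

\section{Preliminaries}\label{s:prelim}

\subsection{Notation and elementary estimates}
We write $\T=\R/\Z$ and identify vector fields with functions, so that $h^*v=(v\circ h)/h'$. For a function $v$ on $\T$, we set $\|v\|_r=\max_{0\le j\le r}\max|v^{(j)}|$. If a diffeomorphism $u$ is close to the identity on an interval, we regard $u-\id$ as a real function there. If this holds on the whole circle, we write $|u|_r=\|u-\id\|_r$.

Let $h$ be a smooth diffeomorphism, let $A$ be an arc or the circle, and let $u=\id+v$ on $A$, with $v$ small in $C^r(A)$. Taylor's formula for $h^{-1}$, with integral remainder, gives
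\begin{equation}\label{eq:conj}
h^{-1}uh=\id+h^*v+O\big(\|v\|_{C^r(A)}^2\big)\quad\text{in }C^r(h^{-1}(A)).
\end{equation}
The constant depends only on $C^{r+2}$ bounds for $h$ near $h^{-1}(A)$ and for $h^{-1}$ near $A$. On the circle, the chain rule and the usual interpolation inequality give, for $r\ge 1$,
\begin{equation}\label{eq:LY}
\|h^*v\|_r\le(\max h')^{r-1}\|v\|_r+C_{h,r}\|v\|_{r-1},\qquad
\|v\|_{r-1}\le C_r\|v\|_0^{1/r}\|v\|_r^{1-1/r}.
\end{equation}

\subsection{Three classical results}

\begin{thm}[Sacksteder; Deroin, Kleptsyn and Navas \cite{DKN07}]\label{t:sack}
A non-elementary subgroup of $\Diff_+^\infty(\T)$ contains an element with a hyperbolic fixed point in the minimal set.
\end{thm}

This is usually stated for finitely generated groups. The general case follows: by compactness of the space of probability measures, some finitely generated subgroup is non-elementary, and its minimal set lies in that of the group.

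A group is \emph{proximal} if every arc has images of arbitrarily small length. A minimal proximal group can send any arc into any open interval.

\begin{thm}[Margulis \cite{Margulis}; Ghys {\cite[\S 5.2]{Ghys01}}]\label{t:centralizer}
Let $G\subset\Homeo_+(\T)$ be minimal and non-elementary. There exists $\zeta\in\Homeo_+(\T)$ of finite order, possibly trivial, which commutes with $G$ and such that the action of $G$ on the circle $\T/\langle\zeta\rangle$ is proximal.
\end{thm}

\begin{thm}[Epstein \cite{Epstein}; Mather \cite{Mather}]\label{t:simple}
For every integer $r\ge3$, the group $\Diff_+^r(\T)$ is simple.
\end{thm}

\subsection{Magnifications}
We recall the expansion procedure of Shub and Sullivan \cite{SS}, with control of all derivatives.

\begin{lem}\label{l:distortion}
Fix a finite set $S\subset\Diff_+^\infty(\T)$ and constants $C,\rho>0$, $0<\theta<1$. There are constants $C_i$ with the following property. Let $F=s_n\cdots s_1$ with $s_j\in S$, and let $V$ be an interval such that $|V|\ge\rho$ and $|s_j\cdots s_1(V)|\le C\theta^j$ for $0\le j\le n$. Then $|F^{(i)}|\le C_iF'$ on $V$, for every $i\ge1$.
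\end{lem}

\begin{proof}
Write $F_j=s_j\cdots s_1$, so that $\log F'=\sum_{j<n}(\log s_{j+1}')\circ F_j$. The oscillation of this sum and of its partial sums on $V$ is uniformly bounded, hence $F_j'=O(\theta^j)$. Suppose the statement holds up to order $i$. Then the derivatives of orders $1,\ldots,i$ of the $j$-th term are $O(\theta^j)$. Those of $\log F'$ are thus bounded, which gives the statement at order $i+1$.
\end{proof}

Let $G\subset\Diff_+^\infty(\T)$. A non-empty compact set $K\subset\T$ is \emph{expandable} if there are a finite set $S\subset G$ and $\lambda>1$ such that for every $x\in K$, some $s\in S$ satisfies $s(x)\in K$ and $s'(x)\ge\lambda$. If $G$ is expanding, then $\T$ is expandable.

Starting from $x\in K$ and applying this rule finitely many times, we obtain an element $E\in G$, which we call a \emph{magnification} at $x$, of \emph{scale} $\ell=1/E'(x)$. The scale can be prescribed in $(0,1]$ up to a bounded factor. There is $\rho>0$, depending only on $S$ and $\lambda$, such that the successive factors of $E^{-1}$ contract the successive images of the $\rho$-neighbourhood of $E(x)$, each with derivative at most $\lambda^{-1/2}$. So Lemma \ref{l:distortion} applies to $E^{-1}$ on this neighbourhood.

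Consider now magnifications $E_n$ at points $x_n\in K$, of scales $\ell_n\to0$. After extraction, $E_n(x_n)$ converges to a point $y\in K$, and the maps $\psi_n=(E_n^{-1}-x_n)/\ell_n$ converge in $C^\infty$, on a neighbourhood of $y$, to a chart $\psi$ with $\psi(y)=0$. We call $\psi$ a \emph{limit chart}. For $f\in G$ we have, wherever the right-hand side is defined,
\begin{equation}\label{eq:zoom}
E_nfE_n^{-1}=\psi_n^{-1}\circ f^\sharp\circ\psi_n,\qquad\text{where }f^\sharp(t)=\frac{f(x_n+\ell_nt)-x_n}{\ell_n}.
\end{equation}
We refer to $f^\sharp$ as the \emph{rescaling} of $f$.

\section{The local closure}\label{s:local}

The goal of this section is the following statement.

\begin{prop}\label{p:local}
Let $G$ be as in Theorem \ref{t:smooth}, and let $\zeta$ be given by Theorem \ref{t:centralizer}. Assume that $G$ preserves no smooth projective structure on $\T$. Then $\zeta$ is a smooth diffeomorphism, and the group induced by $G$ on $\T/\langle\zeta\rangle$ is dense on arcs.
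\end{prop}

\subsection{Translations}
The two results of this subsection are variants of arguments of Rebelo \cite{Rebelo}; see also \cite[\S 2.2]{DKN18}.

\begin{lem}\label{l:translations}
Let $K$ be an expandable set for $G\subset\Diff_+^\infty(\T)$. Suppose that $f_n\in G$, $x_n\in K$ and $\rho_n\in(0,1/2)$ satisfy
\[
\delta_n:=|f_n(x_n)-x_n|>0,\qquad\delta_n/\rho_n\to0,\qquad\eta_n:=\sup_{|x-x_n|\le\rho_n}|f_n'(x)-1|\to0.
\]
Then there is a smooth chart around a point of $K$ in which all sufficiently small translations are $C^1$ limits of elements of $G$, on a fixed neighbourhood of that point.
\end{lem}

\begin{proof}
Choose $N_n\to\infty$ with $N_n\eta_n\to0$ and $N_n\delta_n/\rho_n\to0$, and take magnifications at $x_n$ of scale $\ell_n$ comparable to $N_n\delta_n$. On any compact subset of $\R$, the rescaling of $f_n$ has derivative $1+O(\eta_n)$, and so it has the form $t\mapsto t\pm(\delta_n/\ell_n)(1+o(1))$. Its iterates of order $O(N_n)$ have derivative $1+o(1)$, and every translation is a $C^1$ limit of such iterates. By \eqref{eq:zoom}, a limit chart has the required property.
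\end{proof}

\begin{prop}\label{p:expanding}
A non-elementary subgroup $G\subset\Diff_+^\omega(\T)$ which is not locally discrete is minimal and expanding.
\end{prop}

\begin{proof}
Let $\Lambda$ be the minimal set, and let $f_n\ne\id$ converge to the identity on an open interval $I$ meeting $\Lambda$. By Theorem \ref{t:sack} and minimality of $\Lambda$, some $g\in G$ has a fixed point $p\in\Lambda\cap I$ with $g'(p)<1$. Take an arc $Q\subset I$ centred at $p$ on which $g'<1$, and $h\in G$ with $h(p)\in\Int Q\setminus\{p\}$. For large $m$, the maps $g^m$ and $hg^m$ are uniform contractions of $Q$ into itself, with disjoint images. Their attractor is an expandable Cantor set $K\subset\Lambda\cap Q$. Since $f_n$ is analytic, it moves some $x_n\in K$, and Lemma \ref{l:translations} applies with constant $\rho_n$.

The translations so obtained send points of $\Lambda$ into $\Lambda$. Hence $\Lambda$ has non-empty interior, and $\Lambda=\T$. Let $V$ be an open interval any two points of which are related by one of these translations. It contains a point $q$ of the orbit of $p$, which is a hyperbolic repelling fixed point of some $g_1\in G$. Given $x\in\T$, send it into $V$ by an element of $G$, translate the image to $q$, and apply a large power of $g_1$. The composition has derivative greater than $1$ at $x$, and near $x$ it is a $C^1$ limit of elements of $G$. Thus $G$ is expanding.
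\end{proof}

\subsection{Dilations and regularity of the centralizer}
For the rest of this section, $G$ satisfies the assumptions of Proposition \ref{p:local}. If $\psi:V\to\R$ is a smooth chart, the charts $\psi\circ g$, with $g\in G$, form an invariant atlas of $\T$, by minimality. This atlas is not projective. Therefore:
\begin{equation}\label{eq:nonproj}
\text{\emph{in every chart $V$, some $g\in G$ sends a subinterval of $V$ into $V$ by a non-M\"obius map.}}
\end{equation}

\begin{lem}\label{l:multipliers}
There are elements $f_n\in G$ with fixed points $x_n$ such that $a_n:=\log f_n'(x_n)$ is positive and tends to $0$.
\end{lem}

\begin{proof}
We first check that Lemma \ref{l:translations} applies with $K=\T$. Suppose that a non-trivial $f\in G$ is the identity on an interval, and let $x$ be an endpoint of a maximal such interval. Then $f$ is tangent to the identity at $x$, and we can use the constant sequence $f$, non-fixed points $x_n\to x$, and $\rho_n=|x_n-x|$. If there is no such $f$, we use the sequence given by Definition \ref{d:locdisc}, and non-fixed points in a given compact subinterval.

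Work in the resulting chart, and write $\tau_t$ for the translation by $t$. By \eqref{eq:nonproj}, there are $g\in G$ and a point $x$ such that $x$ and $g(x)$ lie in the neighbourhood given by the lemma, and $g''(x)\ne0$. For small $s\ne0$, put $t=g(x+s)-g(x)$. The map $\tau_{-s}g^{-1}\tau_tg$ fixes $x$, with multiplier $g'(x)/g'(x+s)$. This number is different from $1$, and tends to $1$ as $s\to0$. Near $x$ the map is a $C^1$ limit of elements of $G$, and hyperbolic fixed points persist. Taking inverses if necessary, we get the lemma.
\end{proof}

A smooth embedding of an open interval $V$ into $\T$ is a \emph{local limit} if it is the $C^\infty$ limit, on compact subsets of $V$, of a sequence in $G$. Restrictions, inverses and compositions of local limits are local limits, and so is any embedding which is a limit of local limits. The first assertion of the next lemma is close to the rigidity theorem of Eskif and Rebelo \cite{ER} for analytic groups, where H\"older continuity of the conjugacy also appears.

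\begin{lem}\label{l:dilations}
The homeomorphism $\zeta$ is a smooth diffeomorphism. Moreover, there is a smooth chart in which the dilations $x\mapsto e^tx$, $|t|\le1$, are local limits on a fixed neighbourhood of $0$.
\end{lem}

\begin{proof}
Let $Q$ be a short interval. Some magnification $E$ at its midpoint, with $O(\log(1/|Q|))$ factors, satisfies $|E(Q)|\ge\rho$. Then the length of $E(\zeta^{\pm1}Q)=\zeta^{\pm1}E(Q)$ is bounded below, so $|\zeta^{\pm1}Q|\ge c|Q|^{1/\alpha}$ for some constants $c,\alpha>0$. Thus $\zeta$ and $\zeta^{-1}$ are $\alpha$-H\"older.

This has two consequences. First, if $E$ is a magnification at $x$, then Lemma \ref{l:distortion} also applies to $E^{-1}$ on the image by $\zeta$ of the $\rho$-neighbourhood of $E(x)$. So we have rescalings and limit charts at $\zeta(x)$ as well, with scale $1/E'(\zeta(x))$, and this scale tends to $0$ as the number of factors grows. Second, for $f_n$ and $x_n$ as in Lemma \ref{l:multipliers}, comparing the rates of convergence of backward orbits shows that $b_n:=\log f_n'(\zeta(x_n))$ lies in $[\alpha a_n,a_n/\alpha]$. We may assume $b_n/a_n\to\beta>0$.

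Choose a magnification $E_n$ at $x_n$ so long that, for $|j|\le1+1/a_n$, the rescalings of $f_n^j$ at $x_n$ and at $\zeta(x_n)$ are $1/n$-close to their linear parts in $C^n([-n,n])$. Extract limit charts $\psi$ at $y=\lim E_n(x_n)$ and $\hat\psi$ at $\zeta(y)$. By \eqref{eq:zoom}, for $|t|\le1$ the elements $E_nf_n^{\lfloor t/a_n\rfloor}E_n^{-1}$ converge in $C^\infty$ to $\psi^{-1}(e^t\psi)$ near $y$, and to $\hat\psi^{-1}(e^{\beta t}\hat\psi)$ near $\zeta(y)$. This proves the second assertion.

These elements commute with $\zeta$, so $\chi=\hat\psi\zeta\psi^{-1}$ satisfies $\chi(e^tx)=e^{\beta t}\chi(x)$ near $0$. Hence $\chi(x)$ is a positive multiple of $x^\beta$ for small $x>0$. The set where $\zeta$ is a local smooth diffeomorphism is thus non-empty. It is open and $G$-invariant, so it is the whole circle.
\end{proof}

\subsection{Vector fields}
For an open interval $V$, let $\g(V)$ be the set of smooth vector fields on $V$ whose local flow consists of local limits. It is closed under $C^\infty$ convergence on compact sets, and a field belongs to $\g(V)$ if and only if it belongs to $\g(V')$ for all relatively compact subintervals $V'$. By Trotter's product formula, $\g(V)$ is a vector space. These spaces are preserved under pull-back by local limits. Differentiating the pull-back of one field by the flow of another, we see that $\g(V)$ is a Lie algebra.

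\begin{proof}[Proof of Proposition \ref{p:local}]
By Lemma \ref{l:dilations}, $\zeta$ is smooth and there is a chart $V\cong(-1,1)$ with $x\partial_x\in\g(V)$. In particular $x\mapsto\lambda x$ is a local limit on $V$ for all $0<\lambda\le1$. We may assume that $V$ embeds in $\T/\langle\zeta\rangle$.

By minimality, an element of $G$ sends $0$ into $V\setminus\{0\}$. Pulling back $x\partial_x$, we get $v\in\g(V')$ with $0\in V'$ and $v(0)\ne0$. For small $\lambda>0$ we have $v(\lambda x)\partial_x\in\g(V)$, and letting $\lambda\to0$ gives $\partial_x\in\g(V)$.

Now take any subinterval $V'\subset V$, any $v\in\g(V')$ and any $x_0\in V'$. Using a dilation and a translation, we obtain $v(x_0+\lambda x)\partial_x\in\g(V)$ for small $\lambda>0$. Differentiating three times in $\lambda$ and letting $\lambda\to0$, we find
\begin{equation}\label{eq:cubic}
v'''(x_0)\,x^3\partial_x\in\g(V).
\end{equation}
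Let $g:V'\to V$ be given by \eqref{eq:nonproj}, and let $q\not\equiv0$ be its Schwarzian derivative. The fields $g^*\partial_x=1/g'$ and $g^*(x\partial_x)=g/g'$ belong to $\g(V')$, and both solve the classical equation
\[
v'''+2qv'+q'v=0.
\]
Their Wronskian does not vanish. So at a point where $q\ne0$, their third derivatives cannot both vanish. By \eqref{eq:cubic}, $x^3\partial_x\in\g(V)$. Since $[\partial_x,x^3\partial_x]=3x^2\partial_x$ and $[x^2\partial_x,x^j\partial_x]=(j-2)x^{j+1}\partial_x$, the algebra $\g(V)$ contains all polynomial fields, hence all smooth fields.

Every orientation-preserving embedding of an arc of $V$ into $V$ extends to a compactly supported diffeomorphism of $V$. The latter is the time-one map of a time-dependent vector field, hence a limit of products of flows, hence a local limit. Finally, the group induced on $\T/\langle\zeta\rangle$ is minimal and proximal. Given an arc $A$ and a diffeomorphism $\phi$ of this circle, choose elements $g_1,g_2$ sending $A$ and $\phi(A)$ into $V$. Then $g_2\phi g_1^{-1}$ can be approximated on $g_1(A)$, and so $\phi$ can be approximated on $A$.
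\end{proof}

\section{Groups which are dense on arcs}\label{s:global}

Throughout this section, $G\subset\Diff_+^\infty(\T)$ is dense on arcs.

\subsection{A recursion}\label{ss:recursion}
Fix an integer $r\ge2$. To measure large derivatives, we set
\[
[g](x)=\max\Big\{1,\max_{1\le j\le r}|g^{(j)}(x)|^{1/j}\Big\},\qquad
W(g)=\max_{x\in\T}\max\big\{[g](x),[g^{-1}](x)\big\}.
\]
By the Fa\`a di Bruno formula, there is $c\ge1$, depending only on $r$, such that
\begin{equation}\label{eq:submult}
[gh](x)\le c\,[g](h(x))\,[h](x).
\end{equation}
We write $A=[-\frac14,\frac14]$ and $J=\T\setminus A$. The essential point in the next statement is that $L$ does not depend on $\kappa$.

\begin{prop}\label{p:recursion}
There exists $L=L(r)$ with the following property. For every sufficiently small $\kappa>0$ and every $\delta\in(0,1)$, there are elements $u_n\in G$, numbers $0<\eps_n\le(2\kappa)^n$ and a constant $C$ such that, for all $n\ge 0$:
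\begin{enumerate}[\rm (1)]
\item on $A$ we have $u_n=\id+v_n$, with $\|v_n\|_{C^r(A)}\le C\eps_n$ and $\|v_n-\eps_n\|_{C^1(A)}\le\delta\eps_n$;
\item $W(u_n)\le CL^n$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $A'=[-\frac13,\frac13]$. Fix $\phi_1,\phi_2\in\Diff_+^\infty(\T)$, both equal to $x\mapsto x/2$ near $A'$, and such that the arcs $\phi_1^{-1}(\overline J)$ and $\phi_2^{-1}(\overline J)$ are disjoint. These two arcs are also disjoint from $A'$. Fix an arc $Z$ containing the three of them in its interior.

For small $\kappa$, perturb $\phi_1$ to a diffeomorphism $\phi_{1,\kappa}$ equal to $x\mapsto x/(2+\kappa)$ near $A'$, in such a way that $\phi_{1,\kappa}\to\phi_1$ as $\kappa\to0$. We will choose $f_1,f_2\in G$ close to $\phi_{1,\kappa},\phi_2$ on $Z$. If $\kappa$ is small and the approximations are good enough, then:
\begin{itemize}
\item the arcs $f_1^{-1}(\overline J)$ and $f_2^{-1}(\overline J)$ are disjoint and contained in $\Int Z$, and $f_i(A')\subset\Int A$;
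\item $[f_i]\le M$ on $Z$ and $[f_i^{-1}]\le M$ on $f_i(Z)$, where $M$ depends only on $r$, $\phi_1$ and $\phi_2$.
\end{itemize}
We know nothing about the derivatives of $f_i$ outside $Z$. For $u\in G$, define
\[
\cR u=ab^{-1},\qquad\text{where }a=f_1^{-1}uf_1\text{ and }b=f_2^{-1}uf_2.
\]
We will take $u_n=\cR^nu_0$.

\begin{step}\label{st:contraction}
Contraction on $A$.
\end{step}

Choose an integer $s\ge r$ with $2^{2-s}\le\kappa/4$. On $C^s(A)$ we use the norm
\[
N(v)=|v(0)|+N'(v),\qquad N'(v)=\sum_{j=1}^{s-1}|v^{(j)}(0)|+\max_A|v^{(s)}|,
\]
which is equivalent to the usual one. Taylor's formula gives $\|v-v(0)\|_{C^1(A)}\le N'(v)$.

Consider first the model operator
\[
\phi_{1,\kappa}^*v-\phi_2^*v=(2+\kappa)\,v\Big(\frac{x}{2+\kappa}\Big)-2\,v\Big(\frac x2\Big),\qquad x\in A'.
\]
It multiplies $v^{(j)}(0)$ by $(2+\kappa)^{1-j}-2^{1-j}$. This factor equals $\kappa$ for $j=0$, and for $j\ge1$ its absolute value is at most $\kappa(j-1)2^{-j}\le\kappa/4$.

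Replacing $\phi_{1,\kappa},\phi_2$ by $f_1,f_2$ changes the derivatives of order $j<s$ at $0$ by $o(1)N(v)$, where $o(1)$ tends to zero as the approximations improve. For the derivative of order $s$ we use no cancellation, and bound the two terms separately:
\[
\max_{A'}\big|(f_1^*v-f_2^*v)^{(s)}\big|\le2^{2-s}\max_A|v^{(s)}|+o(1)N(v).
\]

Suppose now that $u=\id+v$ on $A$, with $N(v)$ small. By \eqref{eq:conj}, we have $a-b=f_1^*v-f_2^*v+O(N(v)^2)$ in $C^s(A')$, and $b^{-1}=\id+O(N(v))$ in $C^s(A)$. On $A$ we have $\cR u=\id+\tilde v$, with $\tilde v=(a-b)\circ b^{-1}$. The composition with $b^{-1}$ changes the derivatives of order less than $s$ at $0$, and the bound for the derivative of order $s$, by $O(N(v)^2)$. We can therefore fix $f_1,f_2$, and then $\eps_*\in(0,1)$, so that $N(v)\le2\eps_*$ implies
\begin{equation}\label{eq:cone-est}
|\tilde v(0)-\kappa v(0)|\le\frac{\kappa\delta}{8}N(v),\qquad
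N'(\tilde v)\le\frac\kappa4N'(v)+\frac{\kappa\delta}{8}N(v).
\end{equation}
Consider the condition
\begin{equation}\label{eq:cone}
0<v(0)<\eps_*,\qquad N'(v)<\delta\,v(0).
\end{equation}
It implies $N(v)\le2v(0)$. So \eqref{eq:cone-est} gives $\frac34\kappa v(0)\le\tilde v(0)\le\frac54\kappa v(0)$ and $N'(\tilde v)\le\frac12\kappa\delta v(0)$. As $\kappa$ is small, $\tilde v$ again satisfies \eqref{eq:cone}. All this remains true if $\eps_*$ is decreased.

\begin{step}
Growth on the circle.
\end{step}

Let $u$ satisfy \eqref{eq:cone}. After decreasing $\eps_*$, by an amount depending on $f_1$ and $f_2$, the following holds. By \eqref{eq:conj}, the map $a$ is $C^r$ close to the identity on the whole of $f_1^{-1}(A)$, so that
\[
[a](y),\ [a^{-1}](a(y))\le2\qquad\text{for }y\in f_1^{-1}(A).
\]
Moreover $u(J)$, being the complement of $u(A)$, is close to $J$. Hence for $y\in f_1^{-1}(J)$ both $y$ and $a(y)$ belong to $Z$, and \eqref{eq:submult} gives
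\[
[a](y),\ [a^{-1}](a(y))\le c^2M^2W(u)\qquad\text{for }y\in f_1^{-1}(J).
\]
The same estimates hold for $b$, with $f_2$ in place of $f_1$. Now, for every $y\in\T$,
\[
[ab^{-1}](b(y))\le c\,[a](y)\,[b^{-1}](b(y)),\qquad
[ba^{-1}](a(y))\le c\,[b](y)\,[a^{-1}](a(y)).
\]
Since $f_1^{-1}(J)$ and $f_2^{-1}(J)$ are disjoint, in each product one of the last two factors is at most $2$. Therefore $W(\cR u)\le L\,W(u)$, with $L=4c^3M^2$.

\smallskip
To conclude, choose $u_0\in G$ satisfying \eqref{eq:cone}, by approximating a small rotation on $A$. The elements $u_n=\cR^nu_0$ and the numbers $\eps_n=v_n(0)$ have the required properties.
\end{proof}

\subsection{Elements close to the identity}
Diffeomorphisms with disjoint supports commute. The next proof is an approximate version of this fact.

\begin{prop}\label{p:nondiscrete}
For every $r\ge2$, there is a sequence of non-trivial elements of $G$ converging to the identity in $C^{r-1}(\T)$.
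\end{prop}

\beg{proof}
By density on arcs, we can fix $\gamma\in G$ with $\gamma^{-1}(\overline J)\cap\overline J=\varnothing$, $\gamma(0)\in\Int A$ and $\gamma''(0)\ne0$. Apply Proposition \ref{p:recursion} with $2\kappa L^{2r}<1$, and with $\delta$ small in terms of $\gamma$. Set
\[
\hat u_n=\gamma^{-1}u_n\gamma,\qquad w_n=u_n\hat u_nu_n^{-1}\hat u_n^{-1}.
\]
Then $W(\hat u_n)=O(L^n)$. By \eqref{eq:conj}, on $\gamma^{-1}(A)$ we have $\hat u_n=\id+\hat v_n$, with $\hat v_n=\gamma^*v_n+O(\eps_n^2)$ in $C^r$.

We first show that $w_n\ne\id$ for large $n$. We have
\begin{align*}
u_n\hat u_n(0)-\hat u_nu_n(0)&=v_n'(0)\hat v_n(0)-\hat v_n'(0)v_n(0)+O(\eps_n^3)\\
&=\eps_n^2\left(\frac{\gamma''(0)}{\gamma'(0)^2}+O(\delta)\right)+O(\eps_n^3),
\end{align*}
where the constant in $O(\delta)$ depends only on $\gamma$. By the choice of $\delta$, this is non-zero for large $n$.

Next, write $\T$ as the union of two arcs $P$ and $Q$ with the same endpoints, such that $\overline J\subset\Int P$ and $\gamma^{-1}(\overline J)\subset\Int Q$. On a fixed neighbourhood of $P$, the maps $\hat u_n^{\pm1}$ are $O(\eps_n)$-close to the identity in $C^r$. The same holds for $u_n^{\pm1}$ on a fixed neighbourhood of $Q$. In particular, all four maps are close to the identity near the common endpoints. So any product of at most four of them sends $P$ and $Q$ into their respective $O(\eps_n)$-neighbourhoods.

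On $P$ we write $w_n=(u_n\hat u_nu_n^{-1})\hat u_n^{-1}$ and use the identity
\[
u_n\hat u_nu_n^{-1}-\id=\left(\hat v_n\int_0^1u_n'\circ(\id+t\hat v_n)\,dt\right)\circ u_n^{-1}.
\]
Near $P$, the function in parentheses has $C^{r-1}$ norm $O(\eps_nW(u_n)^r)$. Composing with $u_n^{-1}$ costs a factor $O(W(u_n)^{r-1})$. Hence $\|w_n-\id\|_{C^{r-1}(P)}=O(\eps_nL^{2rn})$. On $Q$ we write $w_n=u_n(\hat u_nu_n^{-1}\hat u_n^{-1})$ and obtain the same bound, exchanging the roles of the two maps. Thus $|w_n|_{r-1}=O\big((2\kappa L^{2r})^n\big)$, which tends to $0$.
\end{proof}

\subsection{A flow in the closure}
The displacement functions $w_n-\id$ may oscillate faster and faster, so that after normalization they need not converge. We correct this by conjugation, using the following elements.

\begin{lem}\label{l:asymmetric}
For every $m\ge1$, there exist disjoint arcs $B,B'$, a number $\Lambda\ge2$ and a finite set $H\subset G$ such that $B\subset\bigcup_{h\in H}h(B)$, and every $h\in H$ satisfies:
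\begin{enumerate}[\rm (1)]
\item $h'\le\Lambda$ on $\T$;
\item $h(B')\subset B'$, and $h'>\Lambda^{-1}$ on $B'$;
\item $h'<\Lambda^{-m}$ on $B$.
\end{enumerate}
\end{lem}

\begin{proof}
Take very short arcs $B$ and $\hat B$ around $0$, with $B\subset\Int\hat B$. Take also a very short open interval $U$, disjoint from $\hat B$ and adjacent to it, and a very short arc $B'$ around $1/2$. For each $y\in B$ there is a smooth diffeomorphism $\phi$ such that
\begin{gather*}
\phi(\hat B\cup\overline U)\subset\Int\hat B,\qquad y\in\Int\phi(B),\qquad\phi'<4^{-m}\text{ on }\hat B,\\
\phi(B')\subset\Int B',\qquad\phi'>1/2\text{ on }B',\qquad\phi'<2\text{ on }\T\setminus U.
\end{gather*}
Indeed, the two long complementary intervals only have to be stretched by a factor close to $1$. These are open conditions on the restriction of $\phi$ to the arc $\T\setminus U$, because this restriction determines the set $\phi(\overline U)$. We can thus take $\phi\in G$. By compactness, there is a finite set $H_0$ of such elements for which the images of $B$ cover $B$.

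Let $H$ be the set of products of $n$ elements of $H_0$. By induction on $n$, the arcs $h(B)$, $h\in H$, cover $B$. A trajectory which visits $U$ enters $\hat B$ at the next step and stays there, so it visits $U$ only once. Hence $h'\le C2^n$ on $\T$ for $h\in H$, where $C=\max_{\phi\in H_0}\max\phi'$. If $2^n\ge\max\{C,2\}$, all the assertions hold with $\Lambda=4^n$.
\end{proof}

The mechanism of the next proof is that of the Doeblin--Fortet and Lasota--Yorke inequalities: a weak norm is forced to grow faster than a strong one, until the two become comparable.

\begin{prop}\label{p:flow}
For every $r\ge2$, the closure of $G$ in $\Diff_+^{r-1}(\T)$ contains a non-trivial element which is the identity on an arc.
\end{prop}

\begin{proof}
Apply Lemma \ref{l:asymmetric} with $m=2r(r+1)$. There are $\delta_0>0$ and $C_0$ such that, if $|w|_r\le\delta_0$, $h\in H$ and $\tilde w=h^{-1}wh$, then $|\tilde w|_0<1/2$ and:
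\begin{enumerate}[(a)]
\item if $|w|_r\ge C_0|w|_0$, then $|\tilde w|_r\le\Lambda^r|w|_r$;
\item $\max_{B'}|\tilde w-\id|\le\Lambda\max_{B'}|w-\id|$;
\item $|\tilde w(x)-x|\ge\Lambda^m|w(h(x))-h(x)|$ for every $x\in B$.
\end{enumerate}
Indeed, (b) and (c) follow from the mean value theorem. For (a), the estimates \eqref{eq:conj} and \eqref{eq:LY} give
\[
|\tilde w|_r\le\big(\Lambda^{r-1}+O(C_0^{-1/r})+O(\delta_0)\big)|w|_r,
\]
with constants depending only on $H$ and $r$.

By Proposition \ref{p:nondiscrete}, $G$ contains non-trivial elements arbitrarily close to the identity in $C^{r+1}$. Finitely many images of $B$ under $G$ cover the circle. Conjugating by one of these finitely many elements, we can bring a point of maximal displacement into $B$. Using the interpolation inequality, we obtain a constant $C_1$, together with elements $w_0\in G$ and points $x_0\in B$ for which $d:=|w_0(x_0)-x_0|>0$ is arbitrarily small and
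\[
|w_0|_0\le C_1d,\qquad|w_0|_r\le C_1d^{1/(r+1)}.
\]
Choose inductively $h_j\in H$ and $x_j\in B$ with $h_j(x_j)=x_{j-1}$, and set $w_j=h_j^{-1}w_{j-1}h_j$. If $|w_i|_r\le\delta_0$ for all $i<j$, then (b) and (c) give
\begin{equation}\label{eq:growth}
\Lambda^{mj}d\le|w_j|_0\le1,\qquad\max_{B'}|w_j-\id|\le C_1\Lambda^jd.
\end{equation}

Fix $n\ge1$. By \eqref{eq:conj}, there is $D_n$ such that $|w_j|_r\le D_nd^{1/(r+1)}$ for all $j\le n$, provided that $d$ is small enough. We also require $D_nd^{1/(2r+2)}\le\min\{\delta_0,1/n\}$. Call an integer $j\ge n$ \emph{admissible} if $|w_i|_r\ge C_0|w_i|_0$ for all $n\le i<j$. We claim that
\begin{equation}\label{eq:staysmall}
|w_j|_r\le D_nd^{1/(2r+2)}\qquad\text{for every admissible }j.
\end{equation}
We argue by induction on $j$. All earlier terms have $|w_i|_r\le\delta_0$, so \eqref{eq:growth} applies and gives $\Lambda^j\le d^{-1/m}$. Then, by (a),
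\[
|w_j|_r\le\Lambda^{rj}D_nd^{1/(r+1)}\le D_nd^{1/(r+1)-r/m}=D_nd^{1/(2r+2)},
\]
which proves the claim.

By \eqref{eq:growth}, the admissible integers are bounded. Let $j$ be the largest one, and write $g_n=w_j$ and $t_n=|g_n|_0>0$. By maximality of $j$, and by \eqref{eq:growth} and \eqref{eq:staysmall},
\[
t_n\le1/n,\qquad|g_n|_r\le C_0t_n,\qquad\max_{B'}|g_n-\id|\le C_1\Lambda^{-(m-1)n}t_n.
\]
The functions $(g_n-\id)/t_n$ are bounded in $C^r$, so a subsequence converges in $C^{r-1}$ to a vector field $v$. It satisfies $\|v\|_0=1$ and vanishes on $B'$. By Euler's method, along this subsequence $g_n^{\lfloor1/t_n\rfloor}$ converges uniformly to the time-one map $\varphi$ of $v$. Since $|g_n|_r\le C_0t_n$, the chain rule and Gr\"onwall's inequality show that these powers and their inverses are bounded in $C^r$. The convergence thus holds in $\Diff_+^{r-1}(\T)$. The map $\varphi$ is the identity on $B'$. As $v$ has zeros, $\varphi$ moves every point at which $v\ne0$, so $\varphi\ne\id$.
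\end{proof}

\begin{proof}[Proof of Theorem \ref{t:global}]
Fix $r\ge3$ and let $\overline G$ be the closure of $G$ in $\Diff_+^r(\T)$. By Proposition \ref{p:flow}, it contains a non-trivial element $\varphi$ supported in the interior of an arc $Z$. Given $\phi\in\Diff_+^\infty(\T)$, take $g_n\in G$ converging to $\phi$ on $Z$. The conjugate $g_n\varphi g_n^{-1}$ depends only on the restriction of $g_n$ to $Z$, and it converges to $\phi\varphi\phi^{-1}$ in $C^r(\T)$. So $\overline G$ contains the conjugates of $\varphi$ by all smooth diffeomorphisms, and hence, by approximation, by all elements of $\Diff_+^r(\T)$. Theorem \ref{t:simple} gives $\overline G=\Diff_+^r(\T)$. Since $r$ is arbitrary, $G$ is dense in the $C^\infty$ topology.
\end{proof}

\section{Proofs of the main results}\label{s:proofs}

\subsection{The alternative}

\begin{proof}[Proof of Theorem \ref{t:smooth}]
Suppose first that $G$ preserves a smooth projective structure. Its developing map embeds $\R$ in the universal cover of $\R\mathbb P^1$, and conjugates the group of lifts of elements of $G$ into $\widetilde{\PSL}(2,\R)$. The image of the unit translation commutes with this group. Centralizers of non-central elements of $\widetilde{\PSL}(2,\R)$ are abelian, whereas $G$ is non-elementary. So this image is central, and $G$ is smoothly conjugate into $\PSL^{(k)}(2,\R)$ for some $k$.

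In this Lie group, convergence to the identity on an interval implies convergence to the identity. Thus the closure of $G$ has a non-zero Lie algebra, normalized by $G$. The normalizer of a proper non-zero subalgebra of $\mathfrak{sl}(2,\R)$ is compact or has a finite orbit on the circle, so it is elementary. Hence $G$ is dense in $\PSL^{(k)}(2,\R)$.

Suppose now that $G$ preserves no smooth projective structure. By Proposition \ref{p:local}, $\zeta$ is smooth, of some finite order $k$. After a smooth conjugacy, obtained by averaging, it is a rotation and $G\subset\Diff^{(k)}(\T)$. By Proposition \ref{p:local} and Theorem \ref{t:global}, $G$ has dense image under the $k$-fold covering homomorphism
\[
\Diff^{(k)}(\T)\to\Diff_+^\infty(\T/\langle\zeta\rangle).
\]
This map is closed, so the closure of $G$ maps onto the target. The closure therefore has finite index, and so is open. As $\Diff^{(k)}(\T)$ is connected, it is the whole group.
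\end{proof}

\begin{proof}[Proof of Theorem \ref{t:analytic}]
The three cases are mutually exclusive. If $G$ is not locally discrete, then Theorem \ref{t:smooth} applies, by Proposition \ref{p:expanding}. It remains to see that the conjugacy can be taken analytic. In view of the previous proof, it suffices to show that the invariant projective structure, or the diffeomorphism $\zeta$, is analytic. By minimality, it is enough to check this near one point.

Take $g\in G$ with a fixed point $p$ of multiplier $\lambda<1$, and an analytic chart at $p$ in which $g(x)=\lambda x$. An invariant projective structure differs from that of the chart by a quadratic differential $q(x)\,dx^2$ with $q(x)=\lambda^2q(\lambda x)$. Hence $q=0$, and the structure is analytic near $p$. If instead $\zeta$ is smooth, then $g$ also has multiplier $\lambda$ at $\zeta(p)$. In analytic linearizing charts at $p$ and $\zeta(p)$ we have $\zeta(\lambda x)=\lambda\zeta(x)$, so $\zeta$ is linear in these charts.
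\end{proof}

\subsection{Applications}
We will use that a proximal group commutes with no non-trivial element of finite order in $\Homeo_+(\T)$. So for such a group, $k=1$ in Theorem \ref{t:smooth}.

\begin{proof}[Proof of Corollary \ref{c:transitive}]
Let $G$ be closed and transitive. If it preserves a probability measure, then it is topologically conjugate to the group of all rotations. A continuous action of a Lie group by smooth diffeomorphisms is smooth \cite[Chapter V]{MZ}, so an orbit map gives a smooth conjugacy. Otherwise, by Theorem \ref{t:sack} and transitivity, every point is a hyperbolic fixed point of some element, and $G$ is expanding. Being uncountable and separable, $G$ is not discrete. We conclude by Theorem \ref{t:smooth}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:lattice}]
The group $G=\langle\Gamma,f\rangle$ is minimal, proximal and expanding, because $\Gamma$ is. Choose a point $x$ at which the germ of $f$ is not M\"obius, and $\mu\in\PSL(2,\R)$ tangent to $f$ at $x$. Take magnifications $E_n,\hat E_n\in\Gamma$ at $x$ and $f(x)$ respectively, with comparable scales tending to $0$. As in \eqref{eq:zoom}, after extraction, $f_n=\hat E_nfE_n^{-1}$ and $\hat E_n\mu E_n^{-1}$ converge in $C^\infty$ to the same embedding near $y=\lim E_n(x)$. This limit is M\"obius, while the germ of $f_n$ at $E_n(x)$ is not. We can thus assume that the $f_n$ are pairwise distinct. Then $f_{n+1}^{-1}f_n\to\id$ near $y$, and $G$ is not locally discrete.

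Since $\Gamma$ has elements with arbitrarily small derivative at any given point, it preserves no non-zero continuous quadratic differential. So the standard projective structure is the only smooth one preserved by $\Gamma$. It is not preserved by $f$, and Theorem \ref{t:smooth} shows that $G$ is dense.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:open}]
Take an irrational rotation, and a diffeomorphism $f$ with exactly three fixed points, exactly one of which is attracting. They generate a group whose closure is transitive. The map $f$ is not conjugate into $\PSL(2,\R)$, and commutes with no non-trivial element of finite order. By Corollary \ref{c:transitive}, the closure is $\Diff_+^\infty(\T)$. So the set in the statement is non-empty.

Now let $G$ be a dense subgroup generated by an $n$-tuple. We check that four properties of $G$ follow from open conditions on finitely many words in the generators.

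First, $G$ is expanding. There are a finite subset of $G$, $\rho>0$ and $\lambda>1$ such that on each arc of length $\rho$, one of these elements has derivative greater than $\lambda$. This condition is open, and it implies that every open interval has an image of length at least $\rho$.

Second, $G$ is minimal and proximal. Fix an arc $B$, an element sending $B$ into $\Int B$ with derivative less than $1$, and finitely many elements for which the images of $\T\setminus B$ cover $\T$. Fix also finitely many arcs $Q_i$ such that every open interval of length $\rho$ contains one of them, and elements sending $\T\setminus\Int Q_i$ into $\Int B$. These conditions are open. Together with the first one, they imply that every open interval has an image containing $\T\setminus B$, and hence minimality and proximality.

Third, some element has at least three hyperbolic fixed points, so the group is not conjugate into $\PSL(2,\R)$.

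Fourth, $G$ is not locally discrete. Take $f_1,f_2,u_0\in G$ as in the proof of Proposition \ref{p:recursion}, chosen so that \eqref{eq:cone-est} holds with $\kappa\delta/16$ in place of $\kappa\delta/8$. The bounds in Step \ref{st:contraction} of that proof depend only on the $C^{s+2}$ distance from $f_1,f_2$ to their models near $A'$. So \eqref{eq:cone-est} persists under small perturbations of $f_1,f_2$, and the open condition \eqref{eq:cone} persists under small perturbations of $u_0$. For the perturbed group, the elements $\cR^ju_0$ are thus still non-trivial, and converge to the identity on $A$.

By Theorem \ref{t:smooth}, every nearby $n$-tuple generates a dense subgroup.
\end{proof}

\end{document}
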